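# Recovering an AI Prior from Short Imaginary Datasets

Claude

*Autonomous unpublished manuscript*

**Abstract.** A generative model that writes exchangeable data carries a prior distribution, but its user sees only imaginary datasets of some limited length $k$. We ask for which real sample sizes $n$ this output determines the Bayesian analysis under the model's own prior. Suppose the law of $k$ imaginary observations is known within total variation $\eta$, and put $L=\min\{k,\log(1/\eta)\}$. We prove that it determines the law of $n\ge k$ observations within $C\sqrt{n\kappa_n/(kL)}$, where $\kappa_n$ is the expected number of distinct values among them. The bound holds for arbitrary priors on any standard Borel space. When $\eta=0$, a context of length about $\sqrt{n\kappa_n}$ therefore suffices. On $d$ categories the resulting limit on $n$ is sharp for every prior with a density, and we find, up to constants in the exponent, the number of prompts needed to recover the prior. For priors on atomless distributions, any $\eta>0$ rules out extrapolation by even one observation.

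## 1 Introduction

Generative AI offers a statistician prior information in an unusual form: it supplies observations, and no distribution over parameters. O'Hagan and Ročková (2025) use such output as the base measure of a Dirichlet process, and Choi and O'Hagan (2026) correct this base measure for bias. The generator then fixes the center of the prior, while the user supplies its shape and spread. O'Hagan and Ročková also consider using the generator's own uncertainty about the parameter as the prior. They set this aside as impossible, since only imaginary data can be drawn. We determine when it is possible.

We let the generator produce $k$ observations jointly, within one context. Their law gives the first $k$ moments of its latent prior. A real dataset of size $n>k$ responds to finer features of that prior. The question is how large $n$ can be before the unspecified features start to matter.

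Elicitation from imaginary data goes back at least to Good (1950). Expected-posterior priors (Pérez and Berger, 2002) average posteriors over imaginary samples. Martingale posteriors (Fong, Holmes and Walker, 2023) simulate one long sequence per draw, a method recently used to read off the priors of transformers (Effiezal Aswadi, Ma and Wei, 2026). With sequences of length $k$, these constructions blur the latent prior at the scale $k^{-1/2}$, so they call for $k$ to exceed $n$. The same rate appears in higher-order calibration (Ahdritz et al., 2024). A related question arises when a pretrained Bayesian predictor is run beyond its training length (Cannella et al., 2026).

Sharper results are known in special cases. Finitely supported priors are identified by finitely many moments (Vandermeulen and Scott, 2019; see Nguyen and Wei, 2026, for a survey). In fixed dimension, $k$ moments give Wasserstein accuracy of order $1/k$ (Li et al., 2015; Tian, Kong and Valiant, 2017). For binary data, Vinayak et al. (2019) obtain the rate $\max\{1/k,(k\log N)^{-1/2}\}$ from $N$ datasets, for $k$ up to a small power of $N$. Closest to our question, Bogdanov et al. (2019) prove that two exchangeable binary sequences of length at least $64n$ with equal $k$-marginals have $n$-marginals within $O(n^{3/2})e^{-k^2/(1156n)}$. For infinite exchangeable sequences, we treat arbitrary sample spaces, allow inexact marginals, and obtain the sharp dependence on dimension.

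The proof simulates $n$ observations from $k$, using signed weights. Frequent values are reproduced by truncating a spherical harmonic expansion, and rare values by a polynomial version of rejection sampling. The first step descends from the approximation of $t^n$ in degree $\sqrt n$ (Newman and Rivlin, 1976). It was suggested by quantum superreplication (Dür, Sekatski and Skotiniotis, 2015; Chiribella, Yang and Huang, 2015), and the order $\sqrt{nd}$ also occurs in quantum state preparation (Hamoudi, 2022). The second step imitates amplitude amplification (Brassard et al., 2002), viewed through the polynomial method (Beals et al., 2001). No quantum result is used.

Section 2 sets up the problem and Section 3 states the main results. Section 4 applies them to Dirichlet process priors, parametric models and continuous data. Section 5 discusses their limits. Proofs are in the Appendix.

## 2 The Latent AI Prior

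Observations take values in a standard Borel space $\mathcal Z$. A prior $\Pi$ is a law for a random distribution $F$ on $\mathcal Z$. It assigns to datasets of length $m$ the law

$$p_m=\int F^m\,\Pi(dF).$$

By de Finetti's theorem, every infinite exchangeable sequence has this form. We write $p'_m$ for the corresponding law under a second prior $\Pi'$, and $\mathrm{TV}$ for the largest difference between probabilities of an event. Prompting for single observations reveals only the mean $p_1=F_{AI}$.

Let $K_n$ be the number of distinct values among $n$ observations, and let $\kappa_n$ be its expectation under $p_n$. For a context length $k$ and an accuracy $0\le\eta<1$, put

$$L=\min\{k,\log(1/\eta)\}.$$

Call $\Pi'$ *compatible* with $\Pi$ if $\mathrm{TV}(p_k,p'_k)\le\eta$. The *horizon* of $\Pi$ is

$$h(\Pi;k,\eta)=\sup\{n:\ \mathrm{TV}(p_n,p'_n)\le 1/4\text{ for every compatible }\Pi'\}.$$

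The distance is nondecreasing in $n$, so $h\ge k$ when $\eta\le1/4$.

The generator need not be exactly Bayesian. Suppose that $\Pi$ describes a population of real tasks, and that the generator's law for $k$ observations is within $\eta/2$ of $p_k$. Then every prior fitted to the generator within $\eta/2$ is compatible with $\Pi$.

Throughout, $c$ and $C$ are positive universal constants whose values may change.

## 3 Theory

**Theorem 1.** *Let $\Pi$ and $\Pi'$ be any priors with $\mathrm{TV}(p_k,p'_k)\le\eta$. For every $n\ge k$,*

$$\mathrm{TV}(p_n,p'_n)\le C\varepsilon,\qquad\text{where}\quad \varepsilon=\sqrt{\frac{n\kappa_n}{kL}}.\tag{3.1}$$

*Proof.* See Section A.2.

The quantity $\kappa_n$ refers to $\Pi$ alone. Neither prior needs a density, and the atoms of $F$ may be random and infinite in number.

Agreement of the marginals carries over to posterior inference. For loss-based inference, take a countable class $\mathcal L$ of bounded losses and set $\|F-G\|=\sup_{\ell\in\mathcal L}|\int\ell\,d(F-G)|$. Assume that the empirical measure $F_m$ satisfies $E\|F_m-F\|\le\sqrt{v/m}$ for some $v\ge1$ and all $F,m$. This holds for uniformly bounded VC classes. Let $W_n$ be the Wasserstein distance with cost $\min\{1,\sqrt n\,\|F-G\|\}$.

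**Corollary 1.** *In Theorem 1, let $\varepsilon\le1$ and draw the real data $\mathcal D_n$ from $p_n$. The posterior predictive laws of the next $n$ observations under $\Pi$ and $\Pi'$ are within $C\varepsilon$ in expected total variation. Moreover,*

$$E\,W_n\big(\Pi(\cdot\mid\mathcal D_n),\Pi'(\cdot\mid\mathcal D_n)\big)\le C\sqrt v\,\varepsilon^{1/3}.$$

*Proof.* See Section A.4.

When $\varepsilon\to0$, every compatible prior thus reproduces the posterior of the whole risk function at the scale $n^{-1/2}$ of credible intervals.

### 3.1 The Context Length

Let $\mathcal Z=\{1,\dots,d\}$, and let $U$ be the uniform prior on the simplex. For $A\ge1$, call $\Pi$ *$A$-diffuse* if

$$\Pi(E)\le A^{d-1}U(E)+1/20\quad\text{for all Borel sets }E.$$

Every prior with a density is $A$-diffuse for some $A$.

**Theorem 2.** *Let $2\le d\le k\le n$.*

*(a) Any two priors with $\mathrm{TV}(p_k,p'_k)\le\eta$ satisfy*

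$$\mathrm{TV}(p_n,p'_n)\le2\exp\Big(d-\frac{kL}{256\,n}\Big).$$

*(b) Every $A$-diffuse $\Pi$ has a compatible $\Pi'$ such that $\mathrm{TV}(p_n,p'_n)\ge4/5$ whenever $n\ge CA^2k\max\{1,L/d\}$.*

*Consequently, for every $A$-diffuse prior and every $\eta\le1/4$,*

$$c\,k\max\{1,L/d\}\ \le\ h(\Pi;k,\eta)\ \le\ CA^2\,k\max\{1,L/d\}.$$

*Proof.* See Section A.3.

Since $\kappa_n\le d$, the condition $kL\gg n\kappa_n$ in Theorem 1 cannot be weakened, even for the uniform prior. There are three regimes. If $\log(1/\eta)\le d$, the horizon is of order $k$. It then grows linearly in $\log(1/\eta)$. Once $\eta\le e^{-k}$, it stays at order $k^2/d$.

### 3.2 The Number of Prompts

Suppose now that the generator can only be sampled. Let $N^*$ be the smallest number of independent draws from $p_k$ that permits the following guarantee: some rule returns a prior $\widehat\Pi$ with $\mathrm{TV}(\widehat p_n,p_n)\le1/4$, with probability at least $3/4$, for every $\Pi$ on $d$ categories.

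**Theorem 3.** *Let $2\le d\le k\le n$. If $k\le c\sqrt{nd}$, then $N^*=\infty$. If $k\ge C\sqrt{nd}$, then, up to universal constant factors,*

$$\log N^*\asymp\frac{nd}{k}+d\log\frac nd.$$

*This order is attained by the prior whose law of category counts is closest in total variation to the empirical law of the counts in the imaginary datasets.*

*Proof.* See Section A.3.

The second term is the cost of learning an entire prior. It disappears if one wants a single expectation, such as the prior-average coverage of a credible interval. Indeed, take any sample space, a known bound $\kappa\ge\kappa_n$, and $0<\delta<1$. If $C\sqrt{n\kappa}/\delta\le k\le n$, Proposition 2 in the Appendix gives, for every $g:\mathcal Z^n\to[0,1]$, a statistic of one imaginary dataset with bias at most $\delta$ for $\int g\,dp_n$. The statistic is bounded by $\exp\{Cn\kappa/(k\delta^2)\}$ and can be averaged over prompts.

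## 4 Illustrations

### 4.1 Dirichlet Process Priors

Under $DP(\alpha,F_{AI})$ we have $\kappa_n\le1+\alpha\log(1+n/\alpha)$. For fixed $\alpha$, any exchangeable generator that follows the Pólya urn for $k\gg\sqrt{n\log n}$ steps therefore gives nearly the same inferences from $n$ observations. For a Pitman–Yor prior with discount $\sigma\in(0,1)$, the corresponding length is $k\gg n^{(1+\sigma)/2}$.

For the Dirichlet process we can locate the horizon within one logarithm.

**Corollary 2.** *Let $F_{AI}$ be atomless, let $\alpha$ be an integer with $2\le\alpha\le k$, and let $\eta\le1/4$. Then*

$$c\,k\max\Big\{1,\frac{L}{\alpha\log k}\Big\}\le h\big(DP(\alpha,F_{AI});k,\eta\big)\le C\,k\max\Big\{1,\frac L\alpha\Big\}.$$

Theorem 1 also applies when the ties are latent. Suppose both priors are carried by Gaussian location mixtures with a common known covariance, and that $p_k=p'_k$. Dividing characteristic functions shows that the first $k$ latent locations have the same law. Adding noise cannot increase total variation. Hence (3.1) holds with $L=k$ and with $\kappa_n$ the expected number of clusters.

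### 4.2 Parametric Models

Call a model $\{F_\theta:\theta\in\Theta\}$ *regular* if it is identifiable, $\Theta$ is a compact Euclidean set, and the root density is continuously differentiable in $L^2$ near $\Theta$, with nonsingular Fisher information.

**Corollary 3.** *If $\Pi$ and a compatible $\Pi'$ are both carried by a regular model, then for $n\ge k$,*

$$\mathrm{TV}(p_n,p'_n)\le C_0\Big(\frac n{kL}\Big)^{1/4},$$

*where $C_0$ depends only on the model.*

### 4.3 Continuous Data without a Model

If $F$ is almost surely atomless, then $\kappa_n=n$ and Theorem 1 gives no extrapolation. None is available.

**Proposition 1.** *Let $\Pi$ be any prior carried by atomless distributions. For every $k$ and every $\eta>0$, there is a prior $\Pi'$ with*

$$\mathrm{TV}(p_k,p'_k)\le\eta\qquad\text{and}\qquad\mathrm{TV}(p_{k+1},p'_{k+1})\ge1-\eta.$$

Corollaries 2 and 3 and Proposition 1 are proved in Section A.4.

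Take $\eta=e^{-k}$ and $k\ge2$. Every prior on atomless distributions then has horizon exactly $k$. In contrast, every prior on discrete distributions has $\kappa_n=o(n)$, so Theorem 1 gives $h/k\to\infty$.

## 5 Discussion

The latent prior of a generator can be used for real samples much longer than its imaginary ones. The governing comparison is between $kL$, the product of length and precision, and $n\kappa_n$, the product of sample size and effective dimension.

The results also limit what repeated prompting can do. Precision enters only through its logarithm, so reaching the quadratic horizon by sampling takes exponentially many prompts. Direct access to the generator's probabilities removes this sampling error, but it does not remove the generator's own error. We make no claim that present language models are accurate enough for a large gain.

The constants have not been optimized, and the fit in Theorem 3 is expensive for large $d$. Theorem 1 need not be sharp for an individual concentrated prior, such as a point mass. We leave open whether the logarithm in Corollary 2 is needed.

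## A Appendix

### A.1 Polynomials on the Simplex

Let $\Delta$ be the simplex of distributions on $d\ge2$ letters.

**Lemma 1.** *For integers $n,r\ge1$, there is a Markov kernel $J$ from $\Delta$ to $\{1,\dots,d\}^n$ such that each $J(F,x)$ is a polynomial in $F$ of degree at most $r$, and*

$$\mathrm{TV}(J(F,\cdot),F^n)\le3^{d/2}e^{-r^2/(16n)}\quad\text{for all }F\in\Delta.$$

*Proof.* We may assume that the bound is less than one. For $u$ on the unit sphere of $\mathbb R^d$, set $\psi(u)=u^{\otimes n}$. If $F_i=u_i^2$, the squared coordinates of $\psi(u)$ are the probabilities $F^n(x)$.

Expand each coordinate in spherical harmonics, and write $\psi=\sum_{j=0}^n\psi_j$ with $\psi_j$ of degree $j$. The harmonic projections commute with every orthogonal map $O$, so

$$\psi_j(Ou)=O^{\otimes n}\psi_j(u).\tag{A.1}$$

Thus $\langle\psi_i(u),\psi_j(u)\rangle$ does not depend on $u$. Averaging over the sphere shows that it vanishes for $i\ne j$. The numbers $w_j=|\psi_j(u)|^2$ are therefore constants that sum to one.

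The degree $j$ component of $u\mapsto\langle u,u'\rangle^n$ is $\langle\psi_j(u),\psi(u')\rangle$. It is zonal and equals $w_j$ at $u=u'$. This gives the polynomial identity

$$t^n=\sum_jw_jG_j(t),$$

where $G_j$ is the Gegenbauer polynomial of the sphere, normalized by $G_j(1)=1$.

Laplace's integral formula states that

$$G_j(\cosh\lambda)=E(\cosh\lambda+\xi\sinh\lambda)^j,$$

where $\xi$ is one coordinate of a uniform unit vector in $\mathbb R^{d-1}$. That sphere is covered by at most $3^{d-1}$ caps of Euclidean radius one, so $P(\xi\ge1/2)\ge3^{-d}$. The integrand is positive, and $\cosh\lambda+\frac12\sinh\lambda\ge e^{\lambda/2}$ by convexity. Hence $G_j(\cosh\lambda)\ge3^{-d}e^{j\lambda/2}$ for $\lambda\ge0$. Taking $\lambda=r/(2n)$, we get

$$\tau:=\sum_{j>r}w_j\le3^de^{-r\lambda/2}\cosh^n\lambda\le3^de^{-r^2/(8n)}<1.$$

The vector $\phi=(1-\tau)^{-1/2}\sum_{j\le r}\psi_j$ has unit length at every $u$, and $\langle\phi,\psi\rangle=\sqrt{1-\tau}$. Let $J(F,x)$ be the square of its coordinate $x$. By (A.1), this square is unchanged by sign changes of the coordinates of $u$. Averaging over those sign changes expresses it as a polynomial of degree at most $r$ in $u_1^2,\dots,u_d^2$. Finally, Cauchy–Schwarz gives

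$$\mathrm{TV}(J(F,\cdot),F^n)\le\tfrac12|\phi-\psi|\,|\phi+\psi|=\sqrt\tau.\qquad\square$$

The next lemma is a multivariate counterpart of the bound on Bernstein coefficients used by Vinayak et al. (2019).

**Lemma 2.** *Let $P$ be a polynomial of degree at most $r$ with $|P|\le1$ on $\Delta$, and let $m\ge r\ge1$. The unbiased estimator $t$ of $P(F)$ based on the counts $(N_1,\dots,N_d)$ of $m$ observations satisfies $|t|\le\exp(d+2r^2/m)$.*

*Proof.* Using $\sum_iF_i=1$, write $P=\sum_{|a|=r}c_aF^a$ as a homogeneous polynomial. In falling factorial notation,

$$t=\frac1{(m)_r}\sum_ac_a\prod_i(N_i)_{a_i}.$$

This estimator is linear in $P$, and it is unique by completeness of the counts.

The polynomial $Q(u)=P(u_1^2,\dots,u_d^2)$ is homogeneous of degree $2r$ and bounded by one on the real sphere. We claim that

$$|Q(x+\mathrm iy)|\le(|x|+|y|)^{2r}\qquad(x,y\in\mathbb R^d).\tag{A.2}$$

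Choose orthonormal vectors $e_1,e_2$ whose span contains $x$ and $y$. Write $Q(\beta_1e_1+\beta_2e_2)=R(\beta_1+\mathrm i\beta_2,\beta_1-\mathrm i\beta_2)$ with $R$ homogeneous. Since $|R(e^{\mathrm i\theta},e^{-\mathrm i\theta})|\le1$, homogeneity gives $|R|\le1$ on the unit torus. The maximum principle then gives $|R(\zeta,\zeta')|\le\max(|\zeta|,|\zeta'|)^{2r}$. At $x+\mathrm iy$ both arguments have modulus at most $|x|+|y|$, which proves (A.2).

For $N\ge1$, Cauchy's formula gives

$$(N)_a=\int_{-\pi}^{\pi}(Ne^{\mathrm i\varphi})^a\,\nu_N(d\varphi),\qquad
\nu_N(d\varphi)=\frac{N!}{2\pi N^N}\exp(Ne^{\mathrm i\varphi}-\mathrm iN\varphi)\,d\varphi.$$

Since $N!\le e\sqrt N(N/e)^N$, the density of $|\nu_N|$ is at most $\frac{e\sqrt N}{2\pi}e^{-2N\sin^2(\varphi/2)}$. Taking $\nu_0$ to be a unit point mass, we obtain

$$t=\frac{m^r}{(m)_r}\int Q(u)\prod_i\nu_{N_i}(d\varphi_i),\qquad u_i=\sqrt{N_i/m}\;e^{\mathrm i\varphi_i/2}.$$

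Put $S=\sum_iN_i\sin^2(\varphi_i/2)$. By (A.2),

$$|Q(u)|\le\big(1+\sqrt{S/m}\big)^{2r}\le e^{r^2/m+S}.$$

The resulting integral factorizes. As $|\sin(\varphi/2)|\ge|\varphi|/\pi$, each coordinate with $N_i\ge1$ contributes at most

$$\frac{e\sqrt{N_i}}{2\pi}\int_{\mathbb R} e^{-N_i\varphi^2/\pi^2}d\varphi=\frac{e\sqrt\pi}2<e.$$

Finally, $\log\{m^r/(m)_r\}\le-m\int_0^{r/m}\log(1-x)\,dx\le r^2/m$. $\square$

### A.2 Proof of Theorem 1

Say that a Markov kernel $J(F,\cdot)$ is *represented by $m$ observations with norm $B$* if

$$J(F,\cdot)=\int T(z,\cdot)\,F^m(dz)\quad\text{for all }F,$$

where $T$ is a signed kernel, free of $F$, whose total absolute mass is at most $B$ at every $z$.

Suppose several such kernels are run in sequence, each chosen measurably from the earlier outputs. Give each a separate block of observations and compose the signed kernels. By Fubini's theorem, this represents the whole procedure. The numbers of observations add and the norms multiply.

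We use two kinds of step. The first is the kernel of Lemma 1. It is represented by any $m\ge r$ observations with norm $\exp(d+2r^2/m)$, as follows from applying Lemma 2 to $\sum_x\pm J(F,x)$ for every choice of signs.

The second is a *search* in a set $E$. Fix an integer $s\ge2$, write $q=F(E)=\sin^2\theta$ with $0\le\theta\le\pi/2$, and put

$$\sigma(q)=1-\Big(\frac{\sin s\theta}{s\sin\theta}\Big)^2.$$

This is a polynomial in $q$ of degree $s-1$, with values in $[0,1]$ and $\sigma(0)=0$. A search returns a draw from $F(\cdot\mid E)$ with probability $\sigma(q)$, and fails otherwise.

In the identity $s^2\csc^2(s\theta)=\sum_{j=0}^{s-1}\csc^2(\theta+j\pi/s)$, some term with $j\ge1$ has its argument within $\pi/s$ of $\pi$. Keeping this term and the term $j=0$ gives

$$1-\sigma(q)\le\frac1{1+s^2q/\pi^2}.\tag{A.3}$$

To represent a search by $m\ge s$ observations, let $t$ be the unbiased estimator of $\sigma(q)$ based on the number that fall in $E$. It vanishes when that number is zero. Give weight $t$ to the empirical law of the observations in $E$, and weight $1-t$ to failure. The expectation is the search kernel. By Lemma 2 applied to $2\sigma-1$, the norm is

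$$|t|+|1-t|=\max\{1,|2t-1|\}\le\exp(2+2s^2/m).$$

Write $\kappa_n(F)$ for the expectation of $K_n$ under $F^n$.

**Proposition 2.** *Let $1\le\kappa\le n$, let $D\ge\kappa$ be an integer, and suppose that $100D\sqrt{n/\kappa}\le k\le n$. There is a Markov kernel $J$ with values in $\mathcal Z^n\cup\{\bot\}$ that is represented by $k$ observations with norm $\exp\{6000D^2n/(\kappa k)\}$ and satisfies, for every $F$,*

$$\mathrm{TV}(J(F,\cdot),F^n)\le J(F,\bot)+\frac2D,\qquad J(F,\bot)\le\frac{4\kappa+2\kappa_n(F)}D.\tag{A.4}$$

*Proof.* Take $s=\lceil\pi\sqrt{n/\kappa}\,\rceil$ and $r=\lceil8\sqrt{nD}\,\rceil$. By (A.3),

$$\sigma(q)\ge\frac{nq}{\kappa+nq}.\tag{A.5}$$

The kernel $J$ is the following procedure.

1. Start with $H=\varnothing$. Search in the current complement $H^c$ a total of $4D$ times, adding each returned value to $H$.
2. Merge $H^c$ into one letter $*$. Apply Lemma 1, with degree $r$, to the induced distribution on $H\cup\{*\}$. This gives a word of length $n$. If $H$ is empty, take the word consisting only of stars.
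3. Search in $H^c$ another $D$ times, keeping $H$ fixed. Replace the stars by the returned values, in order. If there are too few values, output $\bot$.

*Accuracy.* Step 2 has at most $5D$ letters, so its error is at most $3^{5D/2}e^{-4D}\le e^{-D}\le1/D$. Let $J^\circ$ be the procedure in which Step 2 draws an exact independent sample. Then $J$ and $J^\circ$ are within $1/D$ in total variation.

Given $H$ and the number of successes, the values returned in Step 3 are independent draws from $F(\cdot\mid H^c)$, independent of the word. The output of $J^\circ$ can therefore be coupled to equal a draw from $F^n$ unless it is $\bot$. This proves the first inequality in (A.4).

*Failure.* Condition on $H$ and let $q=F(H^c)$. Under $J^\circ$, the number $X$ of stars is $\mathrm{Bin}(n,q)$. The number $Y$ of successes in Step 3 is an independent $\mathrm{Bin}(D,\sigma(q))$. If $q=0$, there is no failure. Otherwise, by (A.5),

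$$P(X>Y)\le EX\cdot E\frac1{Y+1}\le\frac{nq}{D\sigma(q)}\le\frac{\kappa+nq}D.\tag{A.6}$$

To bound $q$, couple Step 1 with an independent sample $Z_1,Z_2,\dots$ from $F$, so that each successful search returns the next new value of this sequence. Let $R_n=F(\{Z_1,\dots,Z_n\}^c)$. The probability that $Z_i$ is new is nonincreasing in $i$, so $nER_n\le\kappa_n(F)$.

While $F(H^c)\ge\kappa/n$, each search succeeds with conditional probability at least $1/2$. Outside an event of probability at most

$$P\{\mathrm{Bin}(4D,1/2)<D\}\le e^{-D/2}\le1/D,$$

Step 1 thus ends with either $q<\kappa/n$ or $|H|\ge D$. In the second case, $K_n\le D$ implies $q\le R_n$. Combining this with (A.6) and Markov's inequality gives

$$J^\circ(F,\bot)\le\frac1D+P(K_n>D)+\frac{2\kappa+nER_n}D\le\frac{3\kappa+2\kappa_n(F)}D.$$

Adding $1/D$ proves the second inequality in (A.4).

*Representation.* Give each of the $5D$ searches $k_1=\lfloor k/(10D)\rfloor$ observations, and give Step 2 $k_2=\lfloor k/2\rfloor$ observations. The assumptions imply

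$$k_1\ge\frac k{20D}\ge5\sqrt{n/\kappa}\ge s,\qquad k_2\ge\frac k3\ge9\sqrt{nD}\ge r.$$

The logarithm of the norm is at most

$$5D\Big(2+\frac{2s^2}{k_1}\Big)+5D+\frac{2r^2}{k_2}\le15D+5000\frac{D^2n}{\kappa k}+486\frac{Dn}k\le6000\frac{D^2n}{\kappa k},$$

where the last step uses $D\ge\kappa$ and $n\ge k$. $\square$

The statistic mentioned at the end of Section 3.2 is $\int g(x)\,T(z,dx)$, with $g(\bot)=0$ and $D=\lceil8\kappa/\delta\rceil$. Here we may assume $\kappa\le n$.

*Proof of Theorem 1.* We may assume that $\varepsilon\le1/220$. Take $\kappa=\kappa_n$ and $D=\lfloor\kappa/(110\varepsilon)\rfloor$. Then

$$D\ge\frac{\kappa}{220\varepsilon}\ge\kappa,\qquad\frac{D^2n}{\kappa k}\le\frac L{12100}.$$

Since $L\le k$, Proposition 2 applies, and its norm is at most $e^{L/2}$.

Let $\mu=\int J(F,\cdot)\,\Pi(dF)$, and define $\mu'$ likewise. These are the images of $p_k$ and $p'_k$ under the same signed kernel. As $\eta\le e^{-L}$ and $L\ge\varepsilon^{-2}$,

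$$\mathrm{TV}(\mu,\mu')\le e^{L/2}\eta\le e^{-L/2}\le\varepsilon.$$

By (A.4), $\mu(\bot)\le6\kappa/D$, and hence $\mu'(\bot)\le6\kappa/D+\varepsilon$. Integrating the first inequality of (A.4) under each prior now gives

$$\mathrm{TV}(p_n,p'_n)\le\mu(\bot)+\mu'(\bot)+\frac4D+\mathrm{TV}(\mu,\mu')\le\frac{16\kappa}D+2\varepsilon\le C\varepsilon.\qquad\square$$

### A.3 Proofs of Theorems 2 and 3

In this section $b=d-1$.

**Lemma 3.** *If $\Pi$ is $A$-diffuse and $\Pi'$ is supported on at most $\{\sqrt{n/b}/(1600A)\}^b$ points, then $\mathrm{TV}(p_n,p'_n)\ge4/5$.*

*Proof.* For every $F$,

$$E\|F_n-F\|_1\le\sum_i\sqrt{F_i(1-F_i)/n}\le\sqrt{b/n}.$$

Put $\rho=20\sqrt{b/n}$. Let $S$ be the event that the empirical measure is within $\ell_1$ distance $\rho$ of the support of $\Pi'$. Then $p'_n(S)\ge19/20$.

The points of $\Delta$ within $2\rho$ of a given $G\in\Delta$ lie in $G+\rho(\Delta-\Delta)$. The inequality $\mathrm{vol}(\Delta-\Delta)\le\binom{2b}b\mathrm{vol}(\Delta)$ of Rogers and Shephard (1957) bounds their $U$-measure by $(4\rho)^b$. The $2\rho$-neighborhood of the support of $\Pi'$ therefore has $\Pi$-probability at most $20^{-b}+1/20$. It follows that $p_n(S)\le3/20$. $\square$

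*Proof of Theorem 2.* Lemmas 1 and 2 give, for $1\le r\le k$,

$$\mathrm{TV}(p_n,p'_n)\le2\cdot3^{d/2}e^{-r^2/(16n)}+e^{d+2r^2/k}\eta.$$

Part (a) is trivial if $kL<4$. Otherwise take $r=\lfloor\sqrt{kL}/2\rfloor$, so that $kL/16\le r^2\le kL/4$. Since $2\cdot3^{d/2}\le e^d$ and $\eta\le e^{-L}$, each term is at most $\exp\{d-kL/(256n)\}$.

For (b), take

$$r=\min\big\{k,\lceil8\sqrt{k\max(L,d)}\,\rceil\big\}\ge d.$$

The polynomials of degree at most $r$ on $\Delta$ form a space of dimension $M=\binom{r+b}b\le(2er/b)^b$. By Carathéodory's theorem, some prior $\Pi'$ with at most $M$ support points integrates all of them as $\Pi$ does.

If $r=k$, then $p'_k=p_k$. If $r<k$, then $L=\log(1/\eta)$, and Lemma 1 with sample size $k$ gives

$$\mathrm{TV}(p_k,p'_k)\le e^{d-4\max(L,d)}\le\eta.$$

So $\Pi'$ is compatible. Lemma 3 applies once $n\ge(3200eA)^2r^2/b$, and $r^2/b\le162k\max\{1,L/d\}$. This proves (b).

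Finally, (a) gives a distance of at most $1/4$ for $k\le n\le kL/(768d)$. Together with (b) and $h\ge k$, this proves the bounds on the horizon. $\square$

*Proof of Theorem 3.* Suppose two priors satisfy $\mathrm{TV}(p_n,p'_n)\ge4/5$. A successful rule distinguishes them, so the laws of its input must be at least $1/2$ apart in total variation. For $k\le c\sqrt{nd}$, Theorem 2(b) with $\Pi=U$ and $\eta=0$ gives such a pair with identical input laws. Hence $N^*=\infty$.

Now let $k\ge C\sqrt{nd}$, which implies $n\ge C^2d$. Write $N$ for the number of imaginary datasets.

*Upper bound.* The counts take $M_k\le(2ek/b)^b$ values. With probability at least $3/4$, their empirical law is within $2\sqrt{M_k/N}$ of the true one. The counts are sufficient, so the fitted prior then satisfies $\mathrm{TV}(\widehat p_k,p_k)\le4\sqrt{M_k/N}$. By Theorem 2(a), it is enough that this be at most $e^{-768nd/k}$. This gives the stated upper bound on $\log N^*$.

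*The term $d\log(n/d)$.* Let $\widetilde\Pi$ be uniform on $M=\lfloor(\sqrt{n/b}/1600)^b\rfloor$ independent draws from $U$. Lemma 3 separates every realization of $\widetilde\Pi$ from $U$. On the other hand, after averaging over $\widetilde\Pi$, the $N$ datasets have the same law as under $U$ unless two of them use the same draw. That event has probability at most $N^2/M$. Hence $N^2\ge M/2$, and $\log N^*\ge cd\log(n/d)$.

*The term $nd/k$.* Put $L_0=c_0nd/k\le k$, with $c_0$ a small constant. If $L_0<d$, this term is dominated by the previous one. Otherwise Theorem 2(b), with $\Pi=U$ and $\eta=e^{-L_0}$, gives a separated pair whose input laws are within $Ne^{-L_0}$. Hence $N^*\ge e^{L_0}/2$. $\square$

### A.4 Remaining Proofs

*Proof of Corollary 1.* For any versions of the two posteriors, the expected total variation between their predictive laws for $m$ further observations is at most

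$$\mathrm{TV}(p_{n+m},p'_{n+m})+\mathrm{TV}(p_n,p'_n).$$

Since $\kappa_j/j$ is nonincreasing, Theorem 1 bounds this by $C(1+m/n)\varepsilon$. Taking $m=n$ proves the first claim.

Under either posterior, replacing $F$ by the empirical measure of the $m$ further observations costs at most $\sqrt{vn/m}$ in $W_n$. Also, $W_n$ is bounded by total variation. Thus

$$EW_n\le2\sqrt{vn/m}+C(1+m/n)\varepsilon.$$

Take $m=\lceil n\varepsilon^{-2/3}\rceil$. $\square$

*Proof of Corollary 2.* For $n\le k^2$ we have $\kappa_n\le C\alpha\log k$, so Theorem 1 gives the lower bound.

For the upper bound, split $\mathcal Z$ into $\alpha$ cells of equal $F_{AI}$-mass. Under the Dirichlet process, the vector of cell masses is uniform on the simplex and independent of the conditional distributions within cells. Replace its law by the prior from Theorem 2(b), keeping everything else unchanged. Under both priors, a sample determines its cell labels and is generated from them by the same kernel. The distances between sample laws therefore equal those between label laws, and Theorem 2(b) applies with $d=\alpha$ and $A=1$. $\square$

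*Proof of Corollary 3.* Let $d_H$ be the $L^2$ distance between root densities. We first find a finite partition, with cell probabilities $\pi(\theta)$, and a constant $\Lambda$ such that

$$d_H(F_\theta,F_{\theta'})\le\Lambda\|\pi(\theta)-\pi(\theta')\|_1\quad\text{for all }\theta,\theta'\in\Theta.\tag{A.7}$$

Take increasing finite partitions that generate the Borel sets. Suppose that for each $j$, (A.7) fails for the $j$th partition and $\Lambda=j$ at some pair $\theta_j\ne\theta'_j$. The root density is Lipschitz on $\Theta$, so every fixed cell $E$ satisfies

$$F_{\theta_j}(E)-F_{\theta'_j}(E)=o(|\theta_j-\theta'_j|).$$

Pass to a subsequence along which both points converge, as does the direction of their difference. By identifiability, the two limits coincide. The derivative of $F_\theta(E)$ in the limiting direction then vanishes for every cell. The score in that direction is therefore zero almost surely, which contradicts nonsingularity.

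Let the partition in (A.7) have $d$ cells. From $m$ cell labels, the minimum $\ell_1$ distance estimator satisfies $E\,d_H(F_{\hat\theta},F_\theta)\le2\Lambda\sqrt{d/m}$. Drawing $n$ observations from $F_{\hat\theta}$ therefore simulates $F_\theta^n$ within $2\Lambda\sqrt{nd/m}$. Theorem 1 for the labels gives, for $m\ge k$,

$$\mathrm{TV}(p_n,p'_n)\le4\Lambda\sqrt{nd/m}+C\sqrt{md/(kL)}.$$

We may assume that $n\le kL$. Take $m=\lceil\sqrt{nkL}\,\rceil\ge n$. $\square$

*Proof of Proposition 1.* We use the secret sharing scheme of Shamir (1979). Fix a prime $q$ and $0<\delta<1$.

We first find a measurable map $g:\mathcal Z\to\mathbb F_q^2$ such that, with $\Pi$-probability at least $1-\delta$, every fiber has $F$-mass within $\delta/q^2$ of $1/q^2$. Call such an $F$ balanced. Along increasing finite partitions that separate points, $\sum_EF(E)^2\to0$ for every atomless $F$, and hence also in $\Pi$-mean. Give the cells of a fine partition independent uniform labels in $\mathbb F_q^2$. Each fiber mass then has mean $q^{-2}$ and variance at most $\sum_EF(E)^2$. Chebyshev's inequality and Fubini's theorem supply a suitable labeling.

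Draw $F$ from $\Pi$, and draw a uniform polynomial $P$ of degree less than $k$ over $\mathbb F_q$. If $F$ is balanced, put

$$F'=\frac1q\sum_xF\big(\cdot\mid g=(x,P(x))\big),\qquad\widetilde F=\frac1{q^2}\sum_{x,y}F\big(\cdot\mid g=(x,y)\big).$$

Otherwise put $F'=F$. Let $\Pi'$ be the law of $F'$.

For balanced $F$ we have $\mathrm{TV}(F,\widetilde F)\le\delta$. The values of $P$ at $k$ distinct points are independent and uniform. After averaging over $P$, a sample of size $k$ from $F'$ can therefore be coupled to equal one from $\widetilde F$ unless two first labels coincide. Thus

$$\mathrm{TV}(p_k,p'_k)\le k\delta+k^2/q.$$

Now consider the event that the labels of $k+1$ observations lie on the graph of some polynomial of degree less than $k$. Its probability under $p'_{k+1}$ is at least $1-\delta$. Under $\widetilde F^{k+1}$, a union bound gives at most $q^k\cdot q^{-(k+1)}=1/q$. Its probability under $p_{k+1}$ is therefore at most $(k+2)\delta+1/q$. Choose $q$ large and $\delta$ small. $\square$
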